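\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title[Fine properties of cylindrical singularities]{Fine properties of cylindrical singularities: uniqueness of tangent cones outside a set of lower dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

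\begin{abstract}
The singular set of an $n$-dimensional area minimizing hypersurface has dimension at most $n-7$, and by work of L.~Simon the tangent cone is unique at $\cH^{n-7}$-a.e.\ singular point. We prove that it is unique outside a set of Hausdorff dimension at most $n-8$, and that outside the same set the singular points lie on countably many $C^1$ submanifolds. Nothing is assumed about integrability of the cones. The same holds for stable minimal hypersurfaces. We obtain the corresponding results for energy minimizing maps into real analytic targets, and for minimizers of the one-phase Bernoulli functional. The method starts from a pair of variational identities used by Krummel and Wickramasekera, following Simon, to study branch points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the singular points of area minimizing hypersurfaces, of energy minimizing maps, and of minimizers of the one-phase Bernoulli functional. In each case a monotonicity formula shows that the rescalings about a point subconverge to a homogeneous limit, called a \emph{blow-up} (or tangent cone, or tangent map). Whether this limit can depend on the subsequence is a basic open question.

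We show that it does not, outside a set whose Hausdorff dimension is a full unit below the maximal dimension of the singular set. Earlier results for arbitrary cones gave at best an exceptional set of measure zero in that maximal dimension. We first describe the background and then state the results.

Consider a minimal submanifold having a multiplicity one tangent cone with an isolated singularity. Uniqueness was proved by Allard and Almgren \cite{AA} when the cone is integrable, and by Simon \cite{Sim83} in general, by means of an infinite dimensional {\L}ojasiewicz inequality. The next case is that of a cylinder $\mathbf C_0\times\R^k$, where $\mathbf C_0$ has an isolated singularity. Simon \cite{Sim93} developed a blow-up method for integrable cylinders. In \cite{Sim95a,Sim95b} he treated arbitrary ones, for multiplicity one classes of minimal submanifolds and for maps into real analytic targets. He obtained $k$-rectifiability of the singular set and uniqueness of the blow-up at $\cH^k$-a.e.\ singular point, where $k$ is the maximal dimension of the singular set. Naber and Valtorta \cite{NV17,NV20} later proved rectifiability of every stratum, and almost everywhere uniqueness of the axis of the blow-ups. For area minimizing hypersurfaces, uniqueness at every point with a cylindrical tangent cone is known under additional hypotheses on $\mathbf C_0$, which hold for the quadratic cones with $k=1$; see \cite{Sim94,Sze,FTW}.

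These results leave open the possibility that uniqueness fails on a set of the same Hausdorff dimension as the whole singular set. Our first theorem excludes this. Precise definitions are in Section~\ref{s:prelim}.

\medskip\noindent
{\bf Theorem A.} \emph{Let $M$ be an area minimizing hypersurface, or more generally a stable minimal hypersurface, of dimension $n\ge 8$ in a smooth Riemannian manifold. There is a set $Z\subset\sing M$ with $\dim_{\cH}Z\le n-8$ such that:
\begin{itemize}
\item[(i)] at each $z\in\sing M\setminus Z$ the tangent cone is unique and has the form $\mathbf C_0\times\R^{n-7}$, and the rescalings of $M$ at scale $\rho$ converge to it at a rate $C_z|\log\rho|^{-\gamma_z}$ with $\gamma_z>0$;
\item[(ii)] $\sing M\setminus Z$ is contained in a countable union of $(n-7)$-dimensional $C^1$ submanifolds.
\end{itemize}}

For instance, an area minimizing hypersurface in $\R^9$ has unique tangent cones outside a set of Hausdorff dimension zero. For stable hypersurfaces the tangent cones may have any multiplicity. Part (ii) strengthens rectifiability, which allows an arbitrary $\cH^{n-7}$-null set to remain uncovered.

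\medskip\noindent
{\bf Theorem B.} \emph{Let $u$ be an energy minimizing map from an open subset of $\R^n$, $n\ge4$, into a compact real analytic Riemannian manifold. There is a set $Z$ with $\dim_{\cH}Z\le n-4$ such that at each point of $\sing u\setminus Z$ the tangent map is unique, with a rate of convergence as in Theorem~A. The set $\sing u\setminus Z$ is contained in a countable union of $(n-3)$-dimensional $C^1$ submanifolds.}
\medskip

For the Bernoulli problem, let $n_*$ be the least dimension in which there is a singular minimizing cone. It satisfies $5\le n_*\le7$ by \cite{JS,DJ}, and the recent preprint \cite{OAI} gives $n_*=7$; we do not use its value. The singular set has dimension at most $n-n_*$ \cite{Wei} and is rectifiable \cite{EE}. Uniqueness is known when one blow-up has an isolated singularity, by Engelstein, Spolaor and Velichkov \cite{ESV} for minimizers and by Carducci and Velichkov \cite{CV} for stationary solutions. For $n>n_*$ we know of no earlier proof of uniqueness even at $\cH^{n-n_*}$-a.e.\ singular point.

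\medskip\noindent
{\bf Theorem C.} \emph{Let $u\ge0$ be a local minimizer of $\int |Du|^2+1_{\{u>0\}}$ in an open subset of $\R^n$, $n>n_*$. There is a set $Z$ with $\dim_{\cH}Z\le n-n_*-1$ such that at each singular free boundary point outside $Z$ the blow-up is unique, with a rate of convergence as in Theorem~A. These points are contained in a countable union of $(n-n_*)$-dimensional $C^1$ submanifolds.}

\medskip\noindent
{\bf Remark.} We do not prove uniqueness at every point. The dimension bound for $Z$ equals the standard bound for the next stratum of the singular set, where the cross-sections of the blow-ups may have singular links and our argument does not apply. A conclusion of similar shape for the thin obstacle problem was obtained, by different means, by Franceschini and Serra \cite{FS}.

\medskip\noindent
{\bf Outline of the proof.} Write points as $(x,y)$, with $y$ in the axis $\R^k$ of a cylinder. In their work on two-valued harmonic functions, Krummel and Wickramasekera \cite[Lemma 6.1 and Theorem 6.2]{KW} combine a monotonicity formula of Weiss type with the outer variation and the inner variation along a field $\psi^2\,(x,0)$. Their computation is modelled on \cite[Section 3]{Sim93}. The terms of first order in the deviation from a cylinder cancel. What remains bounds the $y$-derivatives and the failure of homogeneity by the $L^2$ distance to the cylinder. This leads to an alternative \cite[Lemma 4.5]{KW}: either the singular set has a gap, or that distance decays.

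We use the same cancellation in the opposite direction. Let $\cD$ be the squared $L^2$ norm of the $y$-derivatives and of the failure of homogeneity, at scale $\rho$ about a point $z$. A suitable test field shows that, up to an error of order $\cD+\rho$, the density ratio is an average of energies of spherical slices lying at a definite distance from the axis. The region near the axis, where the gaps are, never has to be examined. The {\L}ojasiewicz inequality on the slices then bounds the excess $W_z(\rho)$ of the density ratio over the density:
\[
W_z(\rho)\le C(\cD+\rho)^{\beta}\quad\text{for some }\beta>\tfrac12. \tag{$\star$}
\]
In turn, $\cD$ is bounded by the drops of the density ratio at any $k+1$ nearby points in general position. The use of the {\L}ojasiewicz inequality on slices, and of monotonicity at several centres, goes back to \cite{Sim95a,Sim95b}.

The second observation is that $(\star)$ is not needed at every scale. Since $W_z$ is monotone, it is enough to apply it once in each range of scales $\rho^\Lambda<\sigma<\rho$, at a scale where the drops are $O(W_z(\rho)/|\log\rho|)$. This already gives $W_z(\rho)\le C|\log\rho|^{-p}$ with $p>1$, which implies uniqueness. The points where no such scale is available lie close to $(k-1)$-dimensional planes at most scales of the range. We cover them by sorting them according to their exceptional scales, as in the quantitative stratification of Cheeger and Naber \cite{CN}, and find that they form a set of dimension at most $k-1$.

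\section{Preliminaries: three classes of variational objects}\label{s:prelim}

We work in $\R^N$ and write $B_\rho=B_\rho(0)$. The letter $T$ stands for an object in one of the three classes below. Each comes with a set $\cP$ of centres, and with rescalings $T_{z,\rho}$ for $z\in\cP$.

\medskip\noindent
{\bf (V) Stationary varifolds.} Here $T=M$ is a stationary integral $n$-varifold in a smooth Riemannian manifold $\cN$, which we embed isometrically in $\R^N$. Let $\mu$ be its weight measure and $\cP=\spt\mu$. The rescaling $M_{z,\rho}$ is the image of $M$ under $X\mapsto(X-z)/\rho$, and has weight $\mu_{z,\rho}$. For $z$ in a compact set and $\rho$ small, the masses $\mu_{z,\rho}(B_{32})$ are bounded and the mean curvature of $M_{z,\rho}$ in $\R^N$ is $O(\rho)$. Thus
\begin{equation}\label{firstvar}
\Big|\int \dv_{M_{z,\rho}}Y\,d\mu_{z,\rho}\Big|\le C\rho\sup|Y|\qquad\text{for }Y\in C^1_c(B_{32};\R^N).
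\end{equation}
Blow-ups are varifold limits of $M_{z,\rho_i}$ with $\rho_i\to0$. They are stationary integral cones.

By a \emph{stable minimal hypersurface} we mean such an $M$ with $\dim\cN=n+1$, whose regular (embedded) part is stable and whose singular set has zero $\cH^{n-2}$ measure. Codimension one area minimizing currents without boundary are examples. We use the compactness and sheeting theorems of Schoen and Simon \cite{SS}; see also \cite{Wic}. They say that the singular set of $M$, and of each blow-up, has dimension at most $n-7$. Moreover, near a regular point of a blow-up, the rescalings converging to it are sums of ordered minimal graphs which converge smoothly.

\medskip\noindent
{\bf (H) Energy minimizing maps.} Here $N=n$, and $T=u$ is a locally energy minimizing map from an open set $\cP\subset\R^n$ into a compact real analytic Riemannian manifold, isometrically embedded in a Euclidean space. We put $u_{z,\rho}(X)=u(z+\rho X)$. For $Y\in C^1_c$,
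\begin{equation}\label{innerH}
\int|Du|^2\dv Y-2\sum_{i,l}D_iY^l\,D_iu\cdot D_lu=0 .
\end{equation}
Blow-ups are strong $W^{1,2}_{\rm loc}$ limits. They are minimizing and homogeneous of degree zero, and the convergence is smooth away from their singular sets, which have dimension at most $n-3$. See \cite{SU} and \cite[Chapters 2 and 3]{Sim96}.

\medskip\noindent
{\bf (B) One-phase minimizers.} Here $N=n$, and $T=u\geq 0$ is a local minimizer of $\int|Du|^2+\chi$, where $\chi=1_{\{u>0\}}$. The set $\cP$ is the free boundary, and $u_{z,\rho}(X)=u(z+\rho X)/\rho$. The function $u$ is locally Lipschitz. For $Y,a\in C^1_c$,
\begin{align}
&\int(|Du|^2+\chi)\dv Y-2\sum_{i,l}D_iY^l\,D_iu\,D_lu=0,\label{innerB}\\
&\int a|Du|^2+u\,Da\cdot Du=0.\label{outerB}
\end{align}
Blow-ups are minimizers, homogeneous of degree one. The convergence to them is locally uniform and strong in $W^{1,2}_{\rm loc}$, the functions $\chi$ converge in $L^1_{\rm loc}$, and the free boundaries converge locally in the Hausdorff distance. Near a regular point of the limiting free boundary, the free boundaries converge smoothly, and the solutions converge smoothly up to them. See \cite{AC,KN,Wei,Vel}.

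\medskip\noindent
{\bf Common notation.} Put $\langle T,f\rangle=\int f\,d\mu$ in class (V), and $\langle T,f\rangle=\int fu$ in the other two. The rates of convergence in Theorems A, B and C refer to the distance
\[
\|T-T'\|=\sup\big\{|\langle T,f\rangle-\langle T',f\rangle| : f\in C^1_c(B_1),\ |Df|\le1\big\}.
\]
Two blow-ups at distance zero coincide, by homogeneity.

The \emph{spine} $S(U)$ of a blow-up $U$ is the largest linear subspace along which $U$ is translation invariant. In all three classes the stratification theorem holds \cite{Whi,Wei}:
\begin{equation}\label{strat}
\dim_{\cH}\{z\in\cP:\ \dim S(U)\le j\text{ for every blow-up $U$ at $z$}\}\le j .
\end{equation}

In classes (H) and (B), $\mu$ and $\mu_{z,\rho}$ denote Lebesgue measure. For a rescaled object we define the \emph{homogeneity defect} $\fh$, and the \emph{translation defect} $\ft_e$ in the direction $e\in\R^N$, as follows. The symbol $\perp$ denotes projection onto the normal space of the varifold.
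\[
\begin{array}{c|ccc}
 &\text{(V)}&\text{(H)}&\text{(B)}\\ \hline
\fh& X^\perp& X\cdot Du& X\cdot Du-u\\
\ft_e& e^\perp& e\cdot Du& e\cdot Du
\end{array}
\]
In each case $\ft_e$ is linear in $e$, and the homogeneity defect about a point $\xi$ is $\fh-\ft_\xi$. If $V$ is a $k$-dimensional subspace with orthonormal basis $e_1,\dots,e_k$, we set
\[
\cD_V(z,\rho)=\int_{B_4}\Big(|\fh|^2+\sum_{j=1}^k|\ft_{e_j}|^2\Big)\,d\mu_{z,\rho},
\]
where the defects are those of $T_{z,\rho}$.

Given $V$, we use coordinates $X=(x,y)\in V^\perp\times V$, and write $r=|x|$ and $m=n-k$. For a compactly supported smooth function $\varphi$ of $(r^2,y)$, define
\[
\cI_T(\varphi)=
\begin{cases}
\int\varphi\,d\mu&\text{in class (V)},\\[2pt]
\int\varphi|Du|^2&\text{in class (H)},\\[2pt]
\int\varphi\,(|Du|^2+\chi)+u^2\,\varphi_r/r&\text{in class (B)}.
\end{cases}
\]

\section{Monotonicity and its first consequences}

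Fix a smooth function $\eta$ on $[0,\infty)$ with $\eta'<0$ on $[0,1)$ and $\eta=0$ on $[1,\infty)$. Let
\[
\zeta(X)=\eta(|X|^2),\qquad \Theta_z(\rho)=\cI_{T_{z,\rho}}(\zeta).
\]
Since $\zeta_r/r=2\eta'(|X|^2)$, this does not depend on $V$. From now on we fix a compact set $K\subset\cP$. Constants $C$ may depend on $T$ and $K$.

\begin{lemma}\label{l:mono}
There are $C_0>0$ and $\rho_0\in(0,1)$ such that, for $z\in K$, the function
\[
W_z(\rho)=\Theta_z(\rho)-\Theta_z(0^+)+C_0\rho
\]
is well defined and nondecreasing on $(0,32\rho_0]$, and satisfies $0\le W_z\le C$. Every blow-up $U$ at $z$ has $\cI_U(\zeta)=\Theta_z(0^+)$. Moreover, set
\[
d_z(\rho)=W_z(32\rho)-W_z(16\rho).
\]
Then for $\rho\le\rho_0$, and for $f\in C^1_c(B_1)$ with $|Df|\le 1$,
\begin{align}
\rho+\int_{B_8}|\fh|^2\,d\mu_{z,\rho}&\le C\,d_z(\rho),\label{drop}\\
\big|\rho\,\partial_\rho\langle T_{z,\rho},f\rangle\big|&\le C\,d_z(\rho)^{1/2}.\label{speed}
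\end{align}
\end{lemma}

\begin{proof}
In class (V), applying \eqref{firstvar} to $Y=fX$ gives
\begin{equation}\label{derivV}
\rho\,\partial_\rho\int f\,d\mu_{z,\rho}=-\int(nf+X\cdot Df)\,d\mu_{z,\rho}=-\int X^\perp\cdot Df\,d\mu_{z,\rho}+O(\rho\sup|f|).
\end{equation}
Taking $f=\zeta$, we get $\rho\Theta_z'=-2\int\eta'|\fh|^2d\mu_{z,\rho}+O(\rho)$.

In class (H), \eqref{innerH} with $Y=\zeta X$ gives $\rho\Theta_z'=-4\int\eta'|\fh|^2$.

In class (B), we have $\Theta_z(\rho)=-2\int_0^1\eta'(t^2)t^{n+1}\mathcal W(t\rho)\,dt$, where
\[
\mathcal W(\sigma)=\sigma^{-n}\int_{B_\sigma(z)}(|Du|^2+\chi)-\sigma^{-n-1}\int_{\partial B_\sigma(z)}u^2 .
\]
Weiss's formula \cite{Wei} states that $\mathcal W'(\sigma)=2\sigma^{-n-2}\int_{\partial B_\sigma(z)}((X-z)\cdot Du-u)^2$. It gives $\rho\Theta_z'=-4\int\eta'|\fh|^2$ again.

Hence, for $C_0$ large and some $c>0$, in all three classes
\[
\rho\,\partial_\rho(\Theta_z+C_0\rho)\ge\rho+c\int_{B_{1/2}}|\fh|^2d\mu_{z,\rho}.
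\]
The function $\Theta_z$ is bounded below, so $\Theta_z(0^+)$ exists. The convergence of the rescalings identifies it with $\cI_U(\zeta)$. Integrating the last inequality over $[16\rho,32\rho]$ and rescaling yields \eqref{drop}. Finally, \eqref{speed} follows from \eqref{drop} and the Cauchy--Schwarz inequality, using \eqref{derivV} in class (V) and the identity $\rho\,\partial_\rho u_{z,\rho}=\fh$ in the other classes.
\end{proof}

Let $\tau\in(0,1)$. We call points $z_0,\dots,z_k$ \emph{$(\tau,\rho)$-independent} if they lie in $B_\rho(z_0)$ and, for $1\le i\le k$, the distance from $z_i$ to the affine span of $z_0,\dots,z_{i-1}$ is at least $\tau\rho$.

\begin{lemma}\label{l:centres}
Let $\rho\le\rho_0$, let $z_0,\dots,z_k\in K$ be $(\tau,\rho)$-independent, and let $V$ be the span of the vectors $z_i-z_0$. Then
\[
\cD_V(z_0,\rho)+\rho\le C(\tau)\sum_{i=0}^k d_{z_i}(\rho).
\]
\end{lemma}

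\begin{proof}
Put $\xi_i=(z_i-z_0)/\rho$. Since $B_4\subset B_8(\xi_i)$, inequality \eqref{drop} at $z_i$ gives
\[
\int_{B_4}|\fh-\ft_{\xi_i}|^2\,d\mu_{z_0,\rho}\le Cd_{z_i}(\rho),\qquad i=0,\dots,k.
\]
As $\xi_0=0$, this bounds $\fh$, and hence each $\ft_{\xi_i}$, in $L^2$. Every unit vector of $V$ is a linear combination of $\xi_1,\dots,\xi_k$ with coefficients bounded in terms of $\tau$ and $k$. The term $\rho$ is bounded by \eqref{drop}.
\end{proof}

\section{Statement of the general results}

Fix an integer $k\ge1$ such that $m=n-k\ge2$. In class (H) we assume $m\ge3$.

\begin{definition}\label{d:regular}
Suppose that $T_{z,\rho_i}$ converges to a blow-up $U$. We say that the convergence is \emph{smooth away from the spine} if the following holds on each compact subset of $\R^N\setminus S(U)$, for large $i$.
\begin{itemize}
\item[(V)] The support of $U$ is a smooth embedded submanifold, and $M_{z,\rho_i}$ is a finite sum of minimal submanifolds of the rescaled ambient manifold. Each of these is the graph of a normal section over a component of $\spt U\setminus S(U)$, and the sections tend to zero in $C^\infty$.
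\item[(H)] The map $U$ is smooth, and $u_{z,\rho_i}\to U$ in $C^\infty$.
\item[(B)] The free boundary of $U$ is regular, the free boundaries converge to it in $C^\infty$, and the solutions converge in $C^\infty$ up to the free boundary.
\end{itemize}
A point $z\in\cP$ is \emph{$k$-regular} if, whenever $\rho_i\to0$ and $T_{z,\rho_i}\to U$ with $\dim S(U)\ge k$, we have $\dim S(U)=k$ and the convergence is smooth away from the spine.
\end{definition}

No condition is imposed on blow-ups whose spine has dimension less than $k$. Our main lemma is the precise form of $(\star)$.

\begin{lemma}\label{l:main}
If $z\in K$ is $k$-regular, there is an integer $L\ge\max\{3,1/\rho_0\}$ such that
\begin{equation}\label{main}
W_z(\rho)\le L\big(\cD_V(z,\rho)+\rho\big)^{\frac12+\frac1L}
\end{equation}
for every $\rho\in(0,1/L]$ and every $k$-dimensional subspace $V\subset\R^N$.
\end{lemma}

It leads to the following theorem, which contains Theorems A, B and C.

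\begin{theorem}\label{t:general}
Let $T$ belong to class {\rm(V)}, {\rm(H)} or {\rm(B)}, and let $\mathcal R_k$ be its set of $k$-regular points. There is a set $Z$ with $\dim_{\cH}Z\le k-1$ such that:
\begin{itemize}
\item[(i)] each $z\in\mathcal R_k\setminus Z$ has a unique blow-up $U_z$, with $\dim S(U_z)=k$, and there are $C_z,\gamma_z>0$ such that $\|T_{z,\rho}-U_z\|\le C_z|\log\rho|^{-\gamma_z}$ for small $\rho$;
\item[(ii)] $\mathcal R_k\setminus Z$ is contained in a countable union of $k$-dimensional $C^1$ submanifolds.
\end{itemize}
\end{theorem}

\begin{remark}
In class (V) the codimension is arbitrary. By Allard's theorem \cite{All}, smooth convergence is automatic when $U$ has multiplicity one and is smooth away from its spine. Theorem~\ref{t:general} therefore applies to the whole singular set in the compact multiplicity one classes of \cite{Sim93,Sim95b}, with $k$ the maximal singular dimension in the class, provided $1\le k\le n-2$.
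\end{remark}

\section{A priori estimates: moving the density away from the axis}

In this section $V=\{0\}\times\R^k$. Let $q=m$ in classes (V) and (B), and $q=m-2$ in class (H). Thus $q\ge1$.

\begin{lemma}\label{l:field}
There are smooth functions $a$, $b=(b_1,\dots,b_k)$ and $g$ of $(r^2,y)$, supported in $\{r\le1,\ |y|\le1\}$, such that $g=0$ for $r\le1/2$ and
\begin{equation}\label{field}
\zeta-g=qa+ra_r+\dv_yb .
\end{equation}
\end{lemma}

\begin{proof}
Choose a radial function $\psi\in C_c^\infty(\{|y|<1\})$ with $\int\psi=1$, and let $\zeta_0(r)=\int\zeta(r,y)\,dy$. Choose $g_0\in C^\infty_c((1/2,1))$ with $\int_0^1(\zeta_0-g_0)r^{q-1}dr=0$. Set $g=g_0(r)\psi(y)$ and
\[
a=\psi(y)\int_0^1(\zeta_0-g_0)(tr)\,t^{q-1}dt,\qquad
b=y\int_0^1(\zeta-\psi\zeta_0)(r,ty)\,t^{k-1}dt .
\]
Then $qa+ra_r=\psi\zeta_0-g$ and $\dv_yb=\zeta-\psi\zeta_0$. The choice of $g_0$ makes $a$ vanish for $r\ge1$. The function $\zeta-\psi\zeta_0$ is radial in $y$ and has zero integral in $y$, so $b$ vanishes for $|y|\ge1$.
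\end{proof}

The next estimate requires no closeness to a cylinder and no information on the singular set.

\begin{proposition}\label{p:move}
For $z\in K$ and $\rho\le\rho_0$,
\[
|\cI_{T_{z,\rho}}(\zeta)-\cI_{T_{z,\rho}}(g)|\le C\big(\cD_V(z,\rho)+\rho\big).
\]
If $U$ is a blow-up with $V\subset S(U)$, then $\cI_U(\zeta)=\cI_U(g)$.
\end{proposition}

\begin{proof}
We drop the subscripts $z,\rho$. Let $e_1,\dots,e_k$ be the coordinate vectors of $V$, and put
\[
h=\fh-\sum_jy_j\ft_{e_j},\qquad Q=|h|^2+\sum_j|\ft_{e_j}|^2 .
\]
In the three classes $h$ equals $x^\perp$, $x\cdot D_xu$ and $x\cdot D_xu-u$ respectively. Also
\begin{equation}\label{Q}
\int_{B_4}Q\,d\mu\le C\cD_V .
\end{equation}
We use the test field $Y=ax+\sum_jb_je_j$. The functions $A=a_r/r$ and $A_j=(b_j)_r/r$ are smooth, and
\[
Da=Ax+D_ya,\qquad Db_j=A_jx+D_yb_j .
\]

\emph{Class} (V). The tangential divergence of the field $x$ is $n-\sum_j(1-|e_j^\perp|^2)=m+\sum_j|e_j^\perp|^2$. Hence
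\[
\dv_MY=a\Big(m+\sum_j|e_j^\perp|^2\Big)+ra_r-x^\perp\cdot(Da)^\perp+\dv_yb-\sum_je_j^\perp\cdot(Db_j)^\perp .
\]
Both $(Da)^\perp$ and $(Db_j)^\perp$ are $O(Q^{1/2})$. By \eqref{field}, $\dv_MY=\zeta-g+O(Q)$, and the claim follows from \eqref{firstvar} and \eqref{Q}.

\emph{Class} (H). We have $\dv Y=ma+ra_r+\dv_yb$ and
\begin{equation}\label{stress}
\sum_{i,l}D_iY^l\,D_iu\cdot D_lu=a|D_xu|^2+(x\cdot D_xu)\cdot(Da\cdot Du)+\sum_jD_{y_j}u\cdot(Db_j\cdot Du).
\end{equation}
The right side is $a|Du|^2+O(Q)$. So \eqref{innerH} gives
\[
\int|Du|^2\big((m-2)a+ra_r+\dv_yb\big)=O(\cD_V),
\]
which is the claim.

\emph{Class} (B). Now $\varphi:=\dv Y=\zeta-g$. Insert $x\cdot D_xu=u+h$ in \eqref{stress}, integrate, and subtract \eqref{outerB}. This gives
\begin{align*}
\int\sum_{i,l}D_iY^lD_iu\,D_lu
&=\int-a|D_yu|^2+h\,Da\cdot Du+\sum_jD_{y_j}u\,Db_j\cdot Du\\
&=\int A\,uh+\sum_jA_j\,uD_{y_j}u+O(\cD_V).
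\end{align*}
Since $uh=\frac12x\cdot D_x(u^2)-u^2$, an integration by parts turns the last integral into
\[
-\frac12\int u^2\Big((m+2)A+rA_r+\sum_jD_{y_j}A_j\Big)=-\frac12\int u^2\,\frac{\varphi_r}r .
\]
Together with \eqref{innerB}, this says that $\cI_u(\varphi)=O(\cD_V)$.

For a blow-up $U$ with $V\subset S(U)$ the same identities hold, with $Q\equiv0$ and with no error term in \eqref{firstvar}.
\end{proof}

The quantity $\cI(g)$ involves only spherical slices away from the axis. To estimate their energies we need the {\L}ojasiewicz--Simon inequality, in the following two forms.

\smallskip
\noindent{\bf (L1)} (\cite[Theorem 3]{Sim83}, \cite[Section 3.14]{Sim96}.) Let $F$ be the area functional on normal graphs $w$ over a smooth closed minimal submanifold of a round sphere, and let $w_0=0$. Alternatively, let $F$ be the energy of maps $w$ from a round sphere into a compact real analytic manifold, and let $w_0$ be a smooth harmonic map. Then there are $C$ and $\theta\in(0,1]$ such that
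\[
|F(w)-F(w_0)|\le C\|\mathcal M(w)\|_{L^2}^{1+\theta}
\]
for all $w$ sufficiently close to $w_0$ in $C^3$. Here $\mathcal M(w)$ is the mean curvature in the sphere, or the tension field.

\smallskip
\noindent{\bf (L2)} (\cite[Theorem 2]{FM}.) Let $\mathcal X\subset\mathcal Y\subset\mathcal X^*$ be continuous embeddings of Banach spaces, such that the resulting bilinear form on $\mathcal X$ is positive definite. Let $F$ be a $C^2$ function near $0\in\mathcal X$ whose differential is given by a real analytic map $\mathcal M$ into $\mathcal Y$. Suppose $\mathcal M(0)=0$ and $D\mathcal M(0):\mathcal X\to\mathcal Y$ is Fredholm of index zero. Then there are $C$ and $\theta\in(0,1]$ such that $|F(v)-F(0)|\le C\|\mathcal M(v)\|_{\mathcal Y}^{1+\theta}$ near $0$.

\smallskip
For class (B) the relevant functional is
\begin{equation}\label{FB}
F(w)=\int_{\{w>0\}}|\nabla w|^2-(m-1)w^2+1,\qquad w:S^{m-1}\to[0,\infty).
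\end{equation}
A {\L}ojasiewicz inequality for it is proved in \cite{CV}; see also \cite{ESV}. We derive the version we need from (L2).

\begin{lemma}\label{l:lojB}
Let $\Omega_0=\{w_0>0\}\subset S^{m-1}$ have smooth boundary, and let $w_0\in C^\infty(\overline\Omega_0)$ satisfy $\Delta w_0+(m-1)w_0=0$ in $\Omega_0$, with $w_0=0$ and $|\nabla w_0|=1$ on $\partial\Omega_0$. There are $C$ and $\theta\in(0,1]$ with the following property. If $\Omega=\{w>0\}$ and $w|_{\overline\Omega}$ are sufficiently close to $\Omega_0$ and $w_0$ in $C^\infty$, and $w=0$ on $\partial\Omega$, then
\[
|F(w)-F(w_0)|\le C\Big(\|\Delta w+(m-1)w\|_{C^1(\overline\Omega)}+\big\|1-|\nabla w|^2\big\|_{C^2(\partial\Omega)}\Big)^{1+\theta}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal X=C^{2,1/2}(\overline\Omega_0)$ and $\mathcal Y=C^{0,1/2}(\overline\Omega_0)\times C^{1,1/2}(\partial\Omega_0)$. Embed $\mathcal X$ in $\mathcal Y$ by $v\mapsto(v,v|_{\partial\Omega_0})$. Embed $\mathcal Y$ in $\mathcal X^*$ by integration over $\Omega_0$ and $\partial\Omega_0$.

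For small $v\in\mathcal X$, define a map $\Phi_v$ on $\overline\Omega_0$, and a function $w_v$ on its image, by
\[
\Phi_v(p)=\frac{p-v(p)\nabla w_0(p)}{|p-v(p)\nabla w_0(p)|},\qquad w_v\circ\Phi_v=(1+v)w_0 .
\]
The function $\kappa=w_0+|\nabla w_0|^2$ is positive on $\overline\Omega_0$. Given $w$ as in the statement, extend it smoothly across $\partial\Omega$ and consider the scalar equation $w(\Phi_v(p))=(1+v(p))w_0(p)$ for $v(p)$. Its derivative in $v(p)$ is close to $-\kappa(p)$. By the implicit function theorem, $w=w_v$ for a function $v$ that is small in $C^\infty$.

After the change of variables $\Phi_v$, the functional $F(w_v)$ is the integral over $\Omega_0$ of a function of $(p,v,\nabla v)$ that is smooth in $p$ and analytic in the other variables. If $\dot w$ is the variation of $w$ at fixed points of the sphere, the first variation of \eqref{FB} is
\[
-2\int_\Omega(\Delta w+(m-1)w)\,\dot w+\int_{\partial\Omega}(1-|\nabla w|^2)\,\frac{\dot w}{|\nabla w|}.
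\]
Here $\dot w\circ\Phi_v$ is $\dot v$ times a function of $(p,v,\nabla v)$, which equals $\kappa$ when $v=0$. So the differential of $v\mapsto F(w_v)$ is the analytic $\mathcal Y$-valued map
\[
\mathcal M(v)=\Big(-2\kappa_1\,(\Delta w_v+(m-1)w_v)\circ\Phi_v,\ \ \kappa_2\,(1-|\nabla w_v|^2)\circ\Phi_v\Big),
\]
where $\kappa_1,\kappa_2$ are positive functions of $(p,v,\nabla v)$. We have $\mathcal M(0)=0$ and
\[
D\mathcal M(0)v=\big(-2\kappa(\Delta+m-1)(\kappa v),\ \ 2\partial_\nu(\kappa v)+cv\big),
\]
with $\nu$ the outer conormal and $c$ a smooth function. This is a Robin problem, so it is Fredholm of index zero. Now apply (L2).
\end{proof}

\begin{proposition}\label{p:slices}
Let $z\in K$ and $\rho_i\to0$. Suppose $T_{z,\rho_i}\to U$ smoothly away from the spine, where $\dim S(U)=k$, and let $V_i$ be $k$-dimensional subspaces converging to $S(U)$. Then there are $C$ and $\beta\in(1/2,1)$ such that, for large $i$,
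\[
W_z(\rho_i)\le C\big(\cD_{V_i}(z,\rho_i)+\rho_i\big)^\beta .
\]
\end{proposition}

\begin{proof}
Apply to $T_{z,\rho_i}$ rotations tending to the identity, so that $V_i=S(U)=\{0\}\times\R^k$. Call the resulting object $T_i$, and write $\cD=\cD_{V_i}(z,\rho_i)$ and $\rho=\rho_i$. Smooth convergence and varifold or $W^{1,2}$ convergence are preserved, and $\cD\to0$. Constants below are independent of $i$. By Lemma~\ref{l:mono} and Proposition~\ref{p:move},
\begin{equation}\label{reduce}
W_z(\rho)\le|\cI_{T_i}(g)-\cI_U(g)|+C(\cD+\rho).
\end{equation}

We work in $\cA=\{1/4\le r\le2,\ |y|\le2\}\subset B_4$, where the convergence is smooth. In each class we shall define a slice $w(r,y)$ of $T_i$, converging smoothly and uniformly in $(r,y)$ to the slice $w_0$ of $U$, and a functional $F$ such that
\begin{equation}\label{slice1}
\cI_{T_i}(g)=\iint g(r,y)\,r^{q-1}F(w(r,y))\,dr\,dy+O(\cD).
\end{equation}
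The same formula holds for $U$, with $w_0$ in place of $w(r,y)$ and without error. We shall also find $\theta\in(0,1]$ such that, for each $\delta\in(0,1)$ and all $(r,y)\in\spt g$,
\begin{equation}\label{slice2}
|F(w(r,y))-F(w_0)|\le C_\delta\big(\rho+\cD^{(1-\delta)/2}\big)^{1+\theta}.
\end{equation}
Choose $\delta$ so small that $\beta=(1-\delta)(1+\theta)/2>1/2$. Then the proposition follows from \eqref{reduce}, \eqref{slice1} and \eqref{slice2}.

To prove \eqref{slice2} we use interpolation. If functions $f_i$ on a fixed bounded Lipschitz domain are bounded in $C^l$ for every $l$, then
\begin{equation}\label{interp}
\|f_i\|_{C^2}\le C_\delta\|f_i\|_{L^2}^{1-\delta}.
\end{equation}

\emph{Class} (V). In $\cA$ the varifold $T_i$ is a sum of sheets. The number of sheets over a component of $U$ equals its multiplicity. It suffices to treat one sheet, since we may add the resulting formulas. Let $\Sigma\subset S^{N-k-1}$ be the corresponding component of the link of the cross-section of $U$. It is a closed minimal submanifold of dimension $m-1$.

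The sheet is transverse to the level sets of $(r,y)$. It can therefore be parametrized as
\[
(r,y,p)\longmapsto(r\,\omega,\ y),\qquad \omega=\frac{p+w(r,y,p)}{|p+w(r,y,p)|},\quad p\in\Sigma,
\]
where $w(r,y,\cdot)$ is a normal section of $\Sigma$ in the sphere and $w\to0$ in $C^\infty$. Let $F(w(r,y))$ be the area of the slice $\omega(r,y,\Sigma)$.

The tangential gradients of $r,y_1,\dots,y_k$ on the sheet have Gram matrix equal to the identity minus the Gram matrix of $(x/r)^\perp,e_1^\perp,\dots,e_k^\perp$. The Jacobian of the map $(r,y)$ is thus $1+O(Q)$. The coarea formula and \eqref{Q} give \eqref{slice1}.

The vectors $(\omega+r\omega_r,0)$ and $(r\omega_{y_j},e_j)$ are tangent to the sheet. Hence
\[
(x/r)^\perp=-r\,\omega_r^\perp,\qquad e_j^\perp=-r\,\omega_{y_j}^\perp .
\]
Since $w_r$ and $w_{y_j}$ are normal to $\Sigma$ and $w$ is small in $C^1$, it follows that $f=(w_r,D_yw)$ satisfies $|f|^2\le CQ$. By \eqref{Q} and \eqref{interp}, $\|f\|_{C^2}\le C_\delta\cD^{(1-\delta)/2}$.

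The mean curvature $H$ of the sheet in $\R^N$ is a smooth function of the $2$-jet of $w$. At a jet for which $f$ and its first derivatives vanish, $H$ equals $1/r$ times the mean curvature $\mathcal M$ of the slice in the sphere. By the mean value theorem,
\[
|\mathcal M(w(r,y))|\le C\big(|H|+\|f\|_{C^1}\big)\le C_\delta\big(\rho+\cD^{(1-\delta)/2}\big).
\]
Now (L1) gives \eqref{slice2}.

\emph{Class} (H). Write $u$ for $T_i$. Let $w(r,y)=u(r\,\cdot,y):S^{m-1}\to\cN$, where $\cN$ is the target, and let $F(w)=\int_{S^{m-1}}|\nabla w|^2$. In $\cA$ we have $|Du|^2=r^{-2}|\nabla w|^2+O(Q)$. This gives \eqref{slice1}, because $q-1=m-3$.

Since $u$ is harmonic, the tension field of $w(r,y)$ is the component tangent to $\cN$ of
\[
-r^2\Big(u_{rr}+\frac{m-1}{r}u_r+\Delta_yu\Big).
\]
We apply \eqref{interp} to $f=(h,D_yu)$, where $h=ru_r$, and then (L1). This gives \eqref{slice2}.

\emph{Class} (B). Write $u$ for $T_i$. Let $w(r,y)=u(r\,\cdot,y)/r$, and let $F$ be as in \eqref{FB}. We have $u_r=w+h/r$, so that
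\[
|Du|^2=|\nabla w|^2+(w+h/r)^2+|D_yu|^2 .
\]
Integrating by parts in $x$,
\[
\int u^2\,\frac{g_r}{r}=-\int g\,\dv_x\Big(\frac{u^2x}{r^2}\Big)=-\int g\,\big(mw^2+2wh/r\big).
\]
When these are added the terms linear in $h$ cancel, and we obtain
\[
\cI_u(g)=\int g\,\big(|\nabla w|^2-(m-1)w^2+\chi+h^2/r^2+|D_yu|^2\big).
\]
This is \eqref{slice1}.

The equation $\Delta u=0$ in $\{u>0\}$ and the condition $|Du|=1$ on the free boundary become
\begin{align*}
\Delta w+(m-1)w&=-h_r-(m-1)h/r-r\Delta_yu&&\text{in }\{w>0\},\\
1-|\nabla w|^2&=h^2/r^2+|D_yu|^2&&\text{on }\partial\{w>0\}.
\end{align*}
The sets $\cA\cap\{u>0\}$ are images of $\cA\cap\{U>0\}$ under diffeomorphisms converging smoothly to the identity. So \eqref{interp} applies on them to $f=(h,D_yu)$. Lemma~\ref{l:lojB} now gives \eqref{slice2}.
\end{proof}

\section{Decay outside a set of lower dimension}

The result of this section is a statement about monotone functions. It does not refer to a variational problem.

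\begin{proposition}\label{p:cover}
Let $E\subset\R^N$ be bounded, $k\ge1$, $\beta\in(1/2,1)$, and $A,\rho_1>0$. For $z\in E$ let $W_z:(0,32\rho_1]\to[0,A]$ be nondecreasing, and put $d_z(\rho)=W_z(32\rho)-W_z(16\rho)$. Suppose that for each $\tau\in(0,1)$ there is $C_\tau$ such that
\begin{equation}\label{hyp}
W_{z_0}(\rho)\le C_\tau\Big(\sum_{i=0}^kd_{z_i}(\rho)\Big)^\beta
\end{equation}
whenever $\rho\le\rho_1$ and $z_0,\dots,z_k\in E$ are $(\tau,\rho)$-independent. Let $p=\beta/(1-\beta)>1$. Then the set
\[
E_\infty=\Big\{z\in E:\ \limsup_{\rho\to0}|\log\rho|^pW_z(\rho)=\infty\Big\}
\]
has Hausdorff dimension at most $k-1$.
\end{proposition}

\begin{proof}
Fix $s>k-1$. We show that $\cH^s(E_\infty)=0$.

There is a constant $C_N\ge1$ with the following property, for every $\tau\in(0,1)$. A subset of a ball of radius $\rho$ can be covered by at most $C_N\tau^{-N}$ balls of radius $\tau\rho$ centred in the subset. If the subset lies within distance $\tau\rho$ of an affine plane of dimension $k-1$, then $C_N\tau^{-(k-1)}$ balls suffice.

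Choose an integer $\Lambda\ge2$, and then $\tau\le1/32$, such that
\begin{equation}\label{choice}
(s-k+1)\Lambda\ge2N+1,\qquad(2C_N)^\Lambda\,\tau\le\tfrac12 .
\end{equation}
For integers $J$ with $\tau^J\le\rho_1$, and for $l\in\{0,\dots,J\}$, put $A_l=2^{-l}A$ and
\[
E(J,l)=\Big\{z\in E:\ W_z(\tau^J)\le A_l,\quad W_z(\tau^{\Lambda J})>C_\tau\big((k+1)A_l/J\big)^\beta\Big\}.
\]

\emph{Step 1: covering $E(J,l)$.} For $z\in E(J,l)$ let
\[
I(z)=\{j:\ J<j<\Lambda J,\ d_z(\tau^j)>A_l/J\}.
\]
The intervals $[16\tau^j,32\tau^j]$ with $j>J$ are disjoint and lie in $(0,\tau^J]$. So $\sum_{j>J}d_z(\tau^j)\le A_l$, and $I(z)$ has at most $J$ elements. There are at most $2^{\Lambda J}$ possibilities for $I(z)$. Fix one of them, $I$, and let
\[
G=\{z\in E(J,l):\ I(z)=I\}.
\]

Let $J<j<\Lambda J$ with $j\notin I$, and let $z_0\in G$. We claim that $G\cap B_{\tau^j}(z_0)$ lies within distance $\tau^{j+1}$ of an affine plane of dimension $k-1$. Otherwise we could choose $z_1,\dots,z_k\in G$, one after another, so that $z_0,\dots,z_k$ are $(\tau,\tau^j)$-independent. All these points satisfy $d_{z_i}(\tau^j)\le A_l/J$. Monotonicity and \eqref{hyp} would then give
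\[
W_{z_0}(\tau^{\Lambda J})\le W_{z_0}(\tau^j)\le C_\tau\big((k+1)A_l/J\big)^\beta,
\]
contrary to $z_0\in E(J,l)$. This proves the claim.

Cover $G$ by at most $C(E)$ unit balls centred in $G$. Refine the cover successively, from radius $\tau^j$ to radius $\tau^{j+1}$, for $j=0,\dots,\Lambda J-1$, always with centres in $G$. At the indices with $j\le J$ or $j\in I$, of which there are at most $2J+1$, the number of balls is multiplied by at most $C_N\tau^{-N}$. At the other indices, by the claim, it is multiplied by at most $C_N\tau^{-(k-1)}$.

Taking the union over $I$ and $l$, we cover $E(J)=\bigcup_lE(J,l)$ by at most
\[
n_J=C(E)\,(J+1)\,(2C_N)^{\Lambda J}\,\tau^{-N(2J+1)-(k-1)\Lambda J}
\]
balls of radius $\tau^{\Lambda J}$. By \eqref{choice},
\[
n_J\,\tau^{s\Lambda J}\le C(E)\,\tau^{-N}(J+1)\,2^{-J},
\]
which is summable in $J$. So the set of points that belong to $E(J)$ for infinitely many $J$ has zero $\cH^s$ measure.

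\emph{Step 2: decay at the remaining points.} Suppose $z\in E\setminus E(J)$ for all $J\ge J_0$. Given such a $J$, let $l\le J$ be the largest index with $W_z(\tau^J)\le A_l$. Then $A_l\le2W_z(\tau^J)+2^{-J}A$. Since $z\notin E(J,l)$,
\[
W_z(\tau^{\Lambda J})\le C_\tau\Big(\frac{k+1}J\,\big(2W_z(\tau^J)+2^{-J}A\big)\Big)^\beta .
\]
Put $a_J=J^pW_z(\tau^J)$. Because $p=\beta(p+1)$, the last inequality gives
\[
a_{\Lambda J}\le C\,(a_J+1)^\beta,
\]
with $C$ independent of $J$. As $\beta<1$, the sequence $a_{\Lambda^iJ_0}$, $i=0,1,2,\dots$, is bounded. Monotonicity of $W_z$ now gives $W_z(\rho)\le C_z|\log\rho|^{-p}$ for all small $\rho$. Thus $z\notin E_\infty$.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Lemma~\ref{l:main}]
If the lemma fails, then for each large $i$ there are $\rho_i\le1/i$ and a $k$-dimensional subspace $V_i$ with
\begin{equation}\label{contra}
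W_z(\rho_i)>i\,\big(\cD_{V_i}(z,\rho_i)+\rho_i\big)^{\frac12+\frac1i}.
\end{equation}
Since $W_z$ is bounded, $\cD_{V_i}(z,\rho_i)\to0$. Pass to a subsequence along which $V_i\to V$ and $T_{z,\rho_i}$ converges to a blow-up $U$.

For $e\in V$, the translation defect $\ft_e$ of $U$ vanishes in $B_4$, and hence everywhere by homogeneity. It follows that $V\subset S(U)$. In class (V) this is because stationarity gives $\int e\cdot Df\,d\mu_U=\int\dv_U(fe)\,d\mu_U=0$ for all test functions $f$.

As $z$ is $k$-regular, $S(U)=V$ and the convergence is smooth away from the spine. Proposition~\ref{p:slices} contradicts \eqref{contra} once $i>C$ and $\frac12+\frac1i<\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:general}]
The set $\cP$ is a countable union of compact sets, so it suffices to treat $\mathcal R_k\cap K$.

\emph{Decay of the density excess.} For each integer $L\ge\max\{3,1/\rho_0\}$, let $E_L$ be the set of $z\in K$ at which \eqref{main} holds for all $\rho\le1/L$ and all $V$. By Lemma~\ref{l:main}, these sets cover $\mathcal R_k\cap K$. By Lemma~\ref{l:centres}, each $E_L$ satisfies the hypotheses of Proposition~\ref{p:cover}, with $\beta=\frac12+\frac1L$ and $\rho_1=1/L$.

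Let $Z$ be the union of the resulting exceptional sets and of the set in \eqref{strat} with $j=k-1$. Then $\dim_{\cH}Z\le k-1$. For each $z\in\mathcal R_k\cap K\setminus Z$ there is $p>1$ such that
\[
W_z(\rho)\le C_z|\log\rho|^{-p}\qquad\text{for small }\rho .
\]

\emph{Proof of} (i). For such $z$ we have
\[
\int_0^\rho d_z(\sigma)\,\frac{d\sigma}\sigma=\int_{16\rho}^{32\rho}W_z(\sigma)\,\frac{d\sigma}\sigma\le W_z(32\rho).
\]
By the Cauchy--Schwarz inequality,
\[
\int_{\rho^2}^{\rho}d_z(\sigma)^{1/2}\,\frac{d\sigma}\sigma\le|\log\rho|^{1/2}\,W_z(32\rho)^{1/2}\le C_z|\log\rho|^{-\gamma},\qquad\gamma=\frac{p-1}2 .
\]
Apply this with $\rho,\rho^2,\rho^4,\dots$ in place of $\rho$, sum, and use \eqref{speed}. The result is
\begin{equation}\label{cauchy}
\|T_{z,\rho}-T_{z,\sigma}\|\le C_z|\log\rho|^{-\gamma}\qquad\text{for all small $\rho$ and all }\sigma\in(0,\rho).
\end{equation}
Hence the blow-up $U_z$ is unique, and the stated rate holds. By the definition of $Z$ we have $\dim S(U_z)\ge k$. Equality holds because $z$ is $k$-regular.

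\emph{Proof of} (ii). For integers $l>1/\rho_0$, let $G_l$ be the set of $z\in K$ such that
\[
\|T_{z,\rho}-T_{z,\sigma}\|\le l\,|\log\rho|^{-1/l}\qquad\text{whenever }0<\sigma<\rho\le1/l .
\]
By \eqref{cauchy}, these sets cover $\mathcal R_k\cap K\setminus Z$. For fixed $\rho$, the map $z\mapsto T_{z,\rho}$ is continuous for the distance $\|\cdot\|$. So $G_l$ is compact. Each $z\in G_l$ has a unique blow-up $U_z$, and $z\mapsto U_z$ is continuous on $G_l$, being a uniform limit of continuous maps.

Translation invariance passes to limits, so $\dim S(U_z)$ is upper semicontinuous on $G_l$. Therefore
\[
G=\{z\in G_l:\ \dim S(U_z)=k\}
\]
is locally compact, and $z\mapsto S(U_z)$ is continuous on $G$.

Let $z_i\ne z_i'$ be points of $G$ converging to $z\in G$. Put $\rho_i=|z_i'-z_i|$, and suppose $(z_i'-z_i)/\rho_i\to e$. For every fixed $R$, the definition of $G_l$ shows that $T_{z_i,R\rho_i}$ and $T_{z_i',R\rho_i}$ both converge to $U_z$ in the distance $\|\cdot\|$. Since $U_z$ is homogeneous, $T_{z_i,\rho_i}$ and $T_{z_i',\rho_i}$ both converge to $U_z$ as distributions on $\R^N$. These two rescalings differ by the translation by $(z_i'-z_i)/\rho_i$. So $U_z$ is invariant under translation by $e$, and by homogeneity $e\in S(U_z)$.

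Thus, uniformly on compact subsets of $G$,
\[
\operatorname{dist}\big(z'-z,\ S(U_z)\big)=o(|z'-z|)\qquad\text{as }|z'-z|\to0 .
\]
It follows that a small compact neighbourhood in $G$ of any point $z_*$ is the graph of a function defined on a compact subset of $S(U_{z_*})$. This function satisfies the hypotheses of Whitney's $C^1$ extension theorem, with derivative given by the planes $S(U_z)$. The neighbourhood therefore lies in a $k$-dimensional $C^1$ submanifold. Countably many such neighbourhoods cover $G$.

In class (V) the planes $S(U_z)$ are tangent to $\cN$. After shrinking the submanifolds, we may project them into $\cN$.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Theorem~\ref{t:general}, it suffices to show that every $z\in\sing M$ is $(n-7)$-regular. Let $M_{z,\rho_i}\to U$ with $\dim S(U)\ge n-7$.

The support of $U$ is not a plane. If it were, the sheeting theorem would express $M$ near $z$ as a sum of ordered minimal graphs. By the strong maximum principle these would be pairwise disjoint or identical, and $z$ would be a regular point.

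Hence $S(U)\subset\sing U$. Since $\dim_{\cH}\sing U\le n-7$, we get $\dim S(U)=n-7$. A singular point outside $S(U)$ would produce an $(n-6)$-dimensional set of singular points, so $\sing U=S(U)$.

The link of the cross-section of $U$ is thus a closed embedded hypersurface of $S^7$, and in particular it is two-sided. The ordered local graphs given by the sheeting theorem therefore fit together into graphs over the components of $\spt U\setminus S(U)$. So the convergence is smooth away from the spine.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $z\in\sing u$, and let $U$ be a blow-up at $z$ with $\dim S(U)\ge n-3$. By the $\varepsilon$-regularity theorem, $U$ is not constant. So $S(U)\subset\sing U$. Since $\dim_{\cH}\sing U\le n-3$, it follows as before that $\dim S(U)=n-3$ and $\sing U=S(U)$. The convergence is smooth away from $\sing U$. Thus $z$ is $(n-3)$-regular, and Theorem~\ref{t:general} applies.
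\end{proof}

\begin{proof}[Proof of Theorem C]
Let $z$ be a singular free boundary point, and let $U$ be a blow-up at $z$ with $\dim S(U)\ge n-n_*$. Since flat free boundaries are regular, $U$ is not a half-space solution. So $S(U)$ consists of singular points of the free boundary of $U$. That singular set has dimension at most $n-n_*$. Hence $\dim S(U)=n-n_*$, and the free boundary of $U$ is regular outside $S(U)$. The convergence is then smooth away from the spine. Thus $z$ is $(n-n_*)$-regular, and Theorem~\ref{t:general} applies.
\end{proof}

\end{document}
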